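# Gabriel's conjecture for convex curves and sharp bounds for the Cauchy integral

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Gabriel's conjecture: if a convex curve Λ lies inside a convex curve Γ and $f$ is analytic inside Γ, then $\int_\Lambda|f|^p|dz|\le 2\int_\Gamma|f|^p|dz|$ for every $p>0$. We also find the best bound for the Cauchy projection on $L^p$ over all convex curves, and we show that the Kerzman–Stein operator of every bounded convex domain has norm less than 1.

## 1. Introduction

Throughout, Ω is a bounded convex plane domain and Γ is its positively oriented boundary. Curves carry arc length measure.

### Previous results

Gabriel's problem, which grew out of the Fejér–Riesz inequality, asks for the least $A$ such that

$$\int_\Lambda |f|^p\,|dz|\le A\int_\Gamma |f|^p\,|dz| \tag{1}$$

for all Ω, all closed convex curves Λ in Ω, and all $f$ analytic in Ω and continuous on $\overline\Omega$.

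Gabriel [G1] proved in 1928 that the best constant is 2 when Γ is a circle. He later proved (1) for general Γ with an absolute constant [G2], and he conjectured that $A=2$. Subsequent work includes that of Carlson [Ca], Beurling [Be] and Granados [Gr], who surveys the subject. The best value on record is $A=3.6$; see [Bu, Gr]. Recent papers such as [Da, HK] treat other classes of functions in the disc.

The dictionary entry in [Bu] also remarks that the value 2 "is not true in general". I know of no example supporting this remark, and Theorem 1 shows that it is incorrect for inequality (1).

We shall study the Cauchy integral

$$\mathcal Cg(z)=\frac1{2\pi i}\int_\Gamma\frac{g(\zeta)}{\zeta-z}\,d\zeta,\qquad z\in\Omega .$$

Its nontangential boundary values define the Cauchy projection $\mathbf C$, which is bounded on $L^p(\Gamma)$ for $1<p<\infty$ [CMM]. The Kerzman–Stein operator is $\mathbf A=\mathbf C-\mathbf C^*$ on $L^2(\Gamma)$ [KS]. For the circle, $\|\mathbf C\|_{p\to p}=1/\sin(\pi/p)$ [HV]. There are $L^2$ results for particular contours [FKS, BR] and general lower bounds [BE]. For smooth nonconvex domains, $\|\mathbf A\|$ can be arbitrarily large [BR]. I know of no earlier sharp bound for the class of convex curves.

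### New results

Put $X_\theta z=\operatorname{Re}(e^{-i\theta}z)$. Let $\gamma:[0,L]\to\mathbb C$ be a path parametrized by arc length. We say that γ has *order at most $N$* if, for almost every $(\theta,x)$, the equation $X_\theta\gamma(s)=x$ has at most $N$ solutions $s$. Thus almost every line meets γ at most $N$ times. Convex curves have order at most 2.

Let $E^p(\Omega)$ be the Smirnov class [Du, Ch. 10]. It contains all bounded analytic functions.

**Theorem 1.** *Let $0<p<\infty$, let $f\in E^p(\Omega)$, and let γ be a path in Ω of order at most $N$. Then*

$$\int_\gamma|f|^p\,|dz|\le N\int_\Gamma|f|^p\,|dz| .$$

*The constant is best possible for every Ω, $p$ and $N$. In particular, (1) holds with $A=2$, and 2 is best possible for every Ω.*

If $f$ is continuous on $\overline\Omega$, then γ may also touch Γ: shrink γ towards an interior point and pass to the limit.

For $1<p<\infty$ put

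$$q=\frac p{p-1},\qquad \kappa_p=\frac1{\sin\frac{\pi}{2\max(p,q)}} .$$

**Theorem 2.** *For $1<p<\infty$, $g\in L^p(\Gamma)$ and γ as above,*

$$\int_\gamma|\mathcal Cg|^p\,|dz|\le \frac N2\,\kappa_p^{\,p}\int_\Gamma|g|^p\,|dz| . \tag{2}$$

*The supremum of $\|\mathbf C\|_{p\to p}$ over all bounded convex domains equals $\kappa_p$. For $p=2$ it is $\sqrt2$.*

**Theorem 3.** *Let Λ be the boundary of a bounded convex domain. There is a constant $a(\Lambda)<2$, invariant under dilations of Λ, such that*

$$\int_\Lambda|\mathcal Cg|^2\,|dz|\le a(\Lambda)\int_\Gamma|g|^2\,|dz| \tag{3}$$

*whenever $\Lambda\subset\Omega$ and $g\in L^2(\Gamma)$. Consequently $\|\mathbf A\|<1$ for every bounded convex domain, and the Szegő projection is given by the norm-convergent series*

$$\mathbf S=\mathbf C\sum_{n\ge0}(-\mathbf A)^n .$$

*The supremum of $\|\mathbf A\|$ over these domains is 1.*

### Method

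Melentijević and Božin [MB] proved the sharp harmonic Fejér–Riesz inequality by treating it as a bound for an integral operator. They applied Schur's test with the real part of $(1-w^2)^{-1/p}$, and then used convexity in an angular parameter to reduce to its degenerate endpoint values.

Our proof has some resemblance to this scheme. The Cauchy kernel is not positive, so Schur's test does not apply to it directly. We place a similar power weight on the circle of *directions*, in the form $(1+\lambda\bar\tau^2)^{-1/p}$, where τ is the unit tangent. We deform the plane by $z\mapsto z+\lambda\bar z$. Subharmonicity in λ reduces the problem to $|\lambda|=1$, where the plane collapses to a line. A Schur test for a positive averaging operator then finishes the proof.

The ingredients have classical antecedents. Holomorphic dependence on λ is a standard device for quasiconformal maps. The reduction to Hilbert transforms resembles the Calderón–Zygmund method of rotations. Counting intersections with lines is in the spirit of Crofton's formula and of [Ca].

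## 2. An averaging formula for polygons

Write $\mathbb E\varphi=\frac1\pi\int_0^\pi\varphi(\theta)\,d\theta$. Let $H$ be the Hilbert transform on $\mathbb R$, normalized so that

$$H\mathbf 1_{(a,b)}(x)=\frac1\pi\log\left|\frac{x-a}{x-b}\right| .$$

Put $P_\pm=\frac12(I\pm iH)$. These are complementary orthogonal projections on $L^2(\mathbb R)$.

In this section Γ is a convex polygon with successive vertices $\zeta_0,\dots,\zeta_n=\zeta_0$; collinear vertices are allowed. The side $[\zeta_{j-1},\zeta_j]$ has length $\ell_j>0$ and unit tangent $\tau_j$, and $g$ equals a constant $c_j$ on it. Fix $1<p<\infty$. All powers are principal powers.

Discard the finitely many $\theta\in[0,\pi)$ for which some $X_\theta\tau_j=0$. For any other θ, put $x_j=X_\theta\zeta_j$, and let $I_j$ be the open interval between $x_{j-1}$ and $x_j$. Define

$$G_\theta^\pm=\sum_{j:\ \pm(x_j-x_{j-1})>0}c_j\,(1+e^{2i\theta}\bar\tau_j^{\,2})^{-1/p}\,\mathbf 1_{I_j},\qquad U_\theta=P_+G_\theta^++P_-G_\theta^- .$$

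For $|\tau|=1$ we have

$$|1+e^{2i\theta}\bar\tau^2|=2|X_\theta\tau| . \tag{4}$$

By convexity, the intervals occurring in $G^+_\theta$ are pairwise disjoint, and so are those in $G^-_\theta$. Since $|I_j|=\ell_j|X_\theta\tau_j|$, identity (4) gives

$$\|G_\theta^+\|_p^p+\|G_\theta^-\|_p^p=\frac12\sum_j|c_j|^p\ell_j=\frac12\|g\|_p^p . \tag{5}$$

When $p=2$, orthogonality therefore gives

$$\|U_\theta\|_2^2\le\tfrac12\|g\|_2^2 . \tag{6}$$

**Lemma 4.** *For each $z\in\Omega$ there is a function $\Phi_z$ in the Hardy space $H^1$ of the unit disc such that*

$$\Phi_z(0)=\mathcal Cg(z),\qquad \Phi_z(e^{2i\theta})=U_\theta(X_\theta z)\quad\text{for almost every }\theta .$$

*In particular,*

$$|\mathcal Cg(z)|\le\exp\mathbb E\log|U_\theta(X_\theta z)| . \tag{7}$$

*Proof.* Put $T_\lambda a=a+\lambda\bar a$. Expanding the product shows that

$$\operatorname{Im}\big(T_\lambda a\ \overline{T_\lambda b}\big)=(1-|\lambda|^2)\operatorname{Im}(a\bar b).$$

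Let $a_j=\zeta_j-z$. Since $z$ is inside the convex polygon, $\operatorname{Im}(a_j\bar a_{j-1})>0$. Hence $T_\lambda a_j/T_\lambda a_{j-1}$ lies in the upper half-plane for all $|\lambda|<1$. Let $L_j(\lambda)$ be its logarithm with imaginary part in $(0,\pi)$, and set

$$\Phi_z(\lambda)=\frac1{2\pi i}\sum_j c_j\,(1+\lambda\bar\tau_j^{\,2})^{-1/p}L_j(\lambda).$$

Since $L_j(0)=\int_{[\zeta_{j-1},\zeta_j]}d\zeta/(\zeta-z)$, we have $\Phi_z(0)=\mathcal Cg(z)$.

Next,

$$L_j(\lambda)=L_j(0)+\log\Big(1+\lambda\frac{\bar a_j}{a_j}\Big)-\log\Big(1+\lambda\frac{\bar a_{j-1}}{a_{j-1}}\Big).$$

So $L_j\in H^r$ for every finite $r$. The factor $(1+\lambda\bar\tau_j^{\,2})^{-1/p}$ belongs to $H^r$ for every $r<p$. Since $p>1$, Hölder's inequality gives $\Phi_z\in H^1$.

Finally, $T_{e^{2i\theta}}a=2e^{i\theta}X_\theta a$. Put $x=X_\theta z$, and exclude the finitely many θ for which $x$ equals some $x_j$. As $\lambda\to e^{2i\theta}$, the quotient $T_\lambda a_j/T_\lambda a_{j-1}$ tends to $(x_j-x)/(x_{j-1}-x)$ from the upper half-plane. This limit is negative exactly when $x\in I_j$. Hence

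$$\frac{L_j(\lambda)}{2\pi i}\longrightarrow\frac12\mathbf 1_{I_j}(x)+\frac{i}{2\pi}\log\left|\frac{x-x_{j-1}}{x-x_j}\right| .$$

The right side is $P_+\mathbf 1_{I_j}(x)$ if $x_j>x_{j-1}$, and $P_-\mathbf 1_{I_j}(x)$ if $x_j<x_{j-1}$. Summing gives the stated boundary values. Inequality (7) is Jensen's inequality for $H^1$. ∎

## 3. The Schur test and the proof of Theorem 1

The next lemma is a Schur test for geometric means. Its proof is the limiting form, as $r\to\infty$, of the $L^r$ Schur test for the positive operator $W\mapsto\mathbb E\,W_\theta(X_\theta z)$.

**Lemma 5.** *If γ has order at most $N$, and $W_\theta(x)\ge0$ is Borel measurable and integrable on $(0,\pi)\times\mathbb R$, then*

$$\int_\gamma\exp\mathbb E\log W_\theta(X_\theta z)\,|dz|\le2N\,\mathbb E\int_{\mathbb R}W_\theta(x)\,dx .$$

*Proof.* Use the test function

$$h(s,\theta)=\big|1+e^{2i\theta}\,\overline{\gamma'(s)}^{\,2}\big|=2|X_\theta\gamma'(s)| .$$

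The mean of $\log|1+w|$ over the unit circle is zero, so $\mathbb E\log h(s,\theta)=0$ for almost every $s$. The inequality of the arithmetic and geometric means gives

$$\exp\mathbb E\log W_\theta(X_\theta\gamma(s))\le\mathbb E\big[h(s,\theta)\,W_\theta(X_\theta\gamma(s))\big].$$

For almost every θ, the change of variables formula for the Lipschitz function $X_\theta\gamma$ gives

$$\int_0^L h(s,\theta)W_\theta(X_\theta\gamma(s))\,ds=2\int_{\mathbb R}W_\theta(x)\,\#\{s:X_\theta\gamma(s)=x\}\,dx\le2N\int_{\mathbb R}W_\theta .$$

Integrate the first inequality in $s$ and apply Tonelli's theorem. ∎

**Step 1: polygons.** In the setting of Section 2, inequality (7) and Lemma 5 with $W_\theta=|U_\theta|^p$ give

$$\int_\gamma|\mathcal Cg|^p\,|dz|\le2N\,\mathbb E\|U_\theta\|_p^p . \tag{8}$$

For $p=2$, we combine this with (6) and obtain

$$\int_\gamma|\mathcal Cg|^2\,|dz|\le N\int_\Gamma|g|^2\,|dz| . \tag{9}$$

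**Step 2: approximation.** Let Ω be any bounded convex domain and let $g$ be continuous on Γ. Inscribe polygons in Γ using partitions whose mesh tends to zero, and put $c_j=g(\zeta_j)$. These polygons are convex, and they eventually contain the compact set γ in their interiors.

By convergence of Riemann–Stieltjes sums, their Cauchy integrals tend to $\mathcal Cg$ uniformly on γ, and $\sum|c_j|^p\ell_j\to\int_\Gamma|g|^p|dz|$. Thus (9) holds for continuous $g$. Since γ has positive distance from Γ, it holds for all $g\in L^2(\Gamma)$ by density.

**Step 3: all exponents.** Let φ map the unit disc conformally onto Ω. We use two standard facts [Du, Ch. 10]:

- $f\in E^p(\Omega)$ if and only if $(f\circ\varphi)(\varphi')^{1/p}\in H^p$.
- Every function in $E^1(\Omega)$, and hence every function in $E^2(\Omega)$, is the Cauchy integral of its boundary values.

Let $f\in E^p(\Omega)$ be nonzero, and let $B$ be the Blaschke product of the zeros of $f\circ\varphi$. The function $f/(B\circ\varphi^{-1})$ has no zeros. Any analytic branch

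$$F=\big(f/(B\circ\varphi^{-1})\big)^{p/2}$$

belongs to $E^2(\Omega)$. We have $|f|^p\le|F|^2$ in Ω, with equality almost everywhere on Γ. Applying (9) to the boundary values of $F$ proves the inequality in Theorem 1.

**Step 4: sharpness.** Choose a point of Γ with a unique supporting line. After a rigid motion, this point is 0 and Ω lies in the upper half-plane. Put $f_\varepsilon(z)=(z+i\varepsilon)^{-2/p}$.

Parametrize Γ by signed arc length $s$ from 0. Then $|\zeta(s)|/|s|\to1$ as $s\to0$, and $|\zeta+i\varepsilon|^2\ge|\zeta|^2+\varepsilon^2$ on Γ. Hence

$$\limsup_{\varepsilon\to0}\ \varepsilon\int_\Gamma|f_\varepsilon|^p\,|dz|\le\pi .$$

The domains $\varepsilon^{-1}\Omega$ increase to the open upper half-plane. So any fixed path γ in that half-plane satisfies $\varepsilon\gamma\subset\Omega$ for small ε, and

$$\varepsilon\int_{\varepsilon\gamma}|f_\varepsilon|^p\,|dz|=\int_\gamma\frac{|dz|}{|z+i|^2}.$$

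Take γ to be a zigzag of $N$ segments, each close to $[-R,R]$. It has order at most $N$, and the last integral can be made arbitrarily close to $N\pi$. For the boundary of the rectangle $[-R,R]\times[\delta,2\delta]$, the integral can be made arbitrarily close to $2\pi$. This proves both sharpness statements. ∎

## 4. Proof of Theorem 2

We use the following known inequality for the analytic and co-analytic projections on the circle:

$$\big(\|P_+h\|_q^q+\|P_-h\|_q^q\big)^{1/q}\le2^{-1/p}\kappa_p\|h\|_q . \tag{10}$$

For $q\ge2$ it is due to Melentijević and Marković [MM]; it is also the case $s=q$ of [Me, Theorem 1]. For $q\le2$ it follows from Kalaj's inequality [Ka],

$$\big\|(|P_+h|^2+|P_-h|^2)^{1/2}\big\|_q\le2^{-1/2}\kappa_p\|h\|_q ,$$

together with $(a^q+b^q)^{1/q}\le2^{1/q-1/2}(a^2+b^2)^{1/2}$.

Inequality (10) also holds on $\mathbb R$. It suffices to check this for the dense class of $h$ with $\hat h\in C_c^\infty(\mathbb R\setminus\{0\})$. For such $h$, the functions $P_\pm h$ are Schwartz, and the periodization $h_R(t)=\sum_k h(R(t+2\pi k))$ commutes with $P_\pm$. For every Schwartz function, $R\int_{-\pi}^\pi|h_R|^q\to\int_{\mathbb R}|h|^q$ as $R\to\infty$. This gives (10) on the line.

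**The upper bound.** By duality, (10) on the line is equivalent to

$$\|P_+u+P_-v\|_p^p\le\tfrac12\kappa_p^{\,p}\big(\|u\|_p^p+\|v\|_p^p\big). \tag{11}$$

With (5), this gives $\|U_\theta\|_p^p\le\frac14\kappa_p^{\,p}\|g\|_p^p$. Now (8) and the approximation in Step 2 prove (2).

Assume $0\in\Omega$, and apply (2) to the curves $r\Gamma$, $0<r<1$. This shows that $\mathcal Cg\in E^p(\Omega)$, so $\mathcal Cg$ has nontangential limits almost everywhere. By convexity, the approach $r\zeta\to\zeta$ is nontangential. Fatou's lemma gives $\|\mathbf Cg\|_p\le\kappa_p\|g\|_p$.

**Sharpness.** Suppose that $\|\mathbf C\|_{p\to p}\le K$ for all rectangles. Let $u,v\in L^p(\mathbb R)$ be supported in $[-R,R]$, and take $\Omega=(-R,R)\times(0,\varepsilon)$. Let $g$ equal $u$ on the bottom side, $v$ on the top side, and 0 on the other sides. If $Q_y$ denotes the Poisson kernel of the half-plane, then

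$$\mathcal Cg(x+iy)=(Q_y*P_+u)(x)+(Q_{\varepsilon-y}*P_-v)(x).$$

As $\varepsilon\to0$, the boundary values on each horizontal side tend to $P_+u+P_-v$ in $L^p(-R,R)$. Letting $R\to\infty$ and using density, we get (11) with $K$ in place of $\kappa_p$. Hence (10) also holds on the line with $K$ in place of $\kappa_p$.

For real $h$ this says $\|h+iHh\|_q\le K\|h\|_q$. Take $h+iHh=c(1-ix)^{-t}$ with $c\in\{1,i\}$, and let $t\downarrow1/q$. The $L^q$ mass moves to infinity, where the argument of $(1-ix)^{-t}$ tends to $\pm\pi t/2$. The two choices of $c$ give

$$K\ge\frac1{\cos\frac\pi{2q}}=\frac1{\sin\frac\pi{2p}}\qquad\text{and}\qquad K\ge\frac1{\sin\frac\pi{2q}} .$$

Thus $K\ge\kappa_p$. ∎

## 5. Proof of Theorem 3

Orient Λ positively, and let $\tau(z)$ be its unit tangent, which exists outside a countable set. Norms of functions on Λ are $L^2(\Lambda)$ norms. Put

$$b_\theta(z)=\big(1+e^{2i\theta}\,\overline{\tau(z)}^{\,2}\big)^{1/2}.$$

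Discard the countably many θ for which $X_\theta$ is constant on a segment of Λ. For any other θ and almost every $z\in\Lambda$, there is exactly one other point $\sigma_\theta z\in\Lambda$ with the same value of $X_\theta$. The involution $\sigma_\theta$ preserves the measure $|b_\theta|^2|dz|=2|dX_\theta|$. Therefore

$$J_\theta u=b_\theta\cdot\big((u/b_\theta)\circ\sigma_\theta\big)$$

is an isometry of $L^2(\Lambda)$. Define

$$D(u)=\mathbb E\|u-J_\theta u\|^2,\qquad c(\Lambda)=\inf_{\|u\|=1}D(u).$$

The functional $D$ is continuous, and $c(\Lambda)$ is invariant under dilations.

**Lemma 6.** $c(\Lambda)>0$.

*Proof.* Let $\mathcal P$ be the set of pairs $(z,w)\in\Lambda^2$ whose unit tangents exist and are different. For these pairs the open chord from $z$ to $w$ lies inside Λ. Define $\beta(z,w)\in(0,\pi)$ by

$$w-z=|w-z|\,\tau(z)e^{i\beta(z,w)} .$$

If $w=\sigma_\theta z$, then $e^{2i\theta}\overline{\tau(z)}^{\,2}=-e^{2i\beta(z,w)}$. Since $1-e^{2i\beta}=2\sin\beta\;e^{i(\beta-\pi/2)}$, we get

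$$\frac{b_\theta(z)}{b_\theta(w)}=\rho(z,w):=\left(\frac{\sin\beta(z,w)}{\sin\beta(w,z)}\right)^{1/2}e^{i(\beta(z,w)-\beta(w,z))/2}.$$

For fixed $z$, change variables from θ to $w$. This gives

$$D(u)=\iint_{\mathcal P}|u(z)-\rho(z,w)u(w)|^2\,k(z,w)\,|dw|\,|dz|,\qquad k(z,w)=\frac{\sin\beta(w,z)}{\pi|z-w|}>0 .$$

*Compactness.* Let $d$ be the diameter of Λ, and choose a disc $B(o,2r)$ inside Λ. Let $\mathcal P_0$ consist of the pairs in $\mathcal P$ whose chord meets $B(o,r)$. On $\mathcal P_0$, both sines are at least $r/d$, and $|z-w|\ge2r$. So ρ and $k$ are bounded there.

The disc $B(o,r)$ subtends an angle of at least $2r/d$ at every $z\in\Lambda$. Hence

$$m(z):=\int\mathbf 1_{\mathcal P_0}(z,w)\,k(z,w)\,|dw|\ge\frac{2r}{\pi d}$$

almost everywhere. The operator

$$Mu(z)=\frac1{m(z)}\int\mathbf 1_{\mathcal P_0}(z,w)\,\rho(z,w)\,k(z,w)\,u(w)\,|dw|$$

has a bounded kernel, so it is compact. By the Cauchy–Schwarz inequality,

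$$\|u-Mu\|^2\le\frac{\pi d}{2r}D(u).$$

Suppose that $\|u_n\|=1$ and $D(u_n)\to0$. Then $u_n-Mu_n\to0$, so a subsequence of $(u_n)$ converges in norm. Its limit $u$ satisfies $\|u\|=1$ and $D(u)=0$. Thus $u(z)=\rho(z,w)u(w)$ almost everywhere on $\mathcal P$.

*Going around a triangle.* For almost every triple $(z_1,z_2,z_3)$ with pairwise different tangents, it follows that

$$u(z_1)=\rho(z_1,z_2)\rho(z_2,z_3)\rho(z_3,z_1)\,u(z_1).$$

Write $\beta_{jk}=\beta(z_j,z_k)$. The product of the three factors has argument

$$\tfrac12\big[(\beta_{12}-\beta_{13})+(\beta_{23}-\beta_{21})+(\beta_{31}-\beta_{32})\big].$$

The three differences are the interior angles of the triangle $z_1z_2z_3$, all taken with the same sign. So the argument is $\pm\pi/2$, and $u(z_1)=0$.

The tangent of Λ is not almost everywhere confined to two values, because Λ is closed and does not lie in a line. Hence, for almost every $z_1$, the admissible pairs $(z_2,z_3)$ have positive measure. By Fubini's theorem $u=0$ almost everywhere, which is a contradiction. ∎

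**Proof of (3).** First let Γ and $g$ be as in Section 2, with $p=2$. On Λ put

$$F=\mathcal Cg,\qquad V_\theta=b_\theta\cdot(U_\theta\circ X_\theta).$$

By Lemma 4, the function $(1+\lambda\overline{\tau(z)}^{\,2})^{1/2}\Phi_z(\lambda)$ belongs to $H^1$. Its mean value property gives $\mathbb EV_\theta(z)=F(z)$. By (4), a change of variables and (6),

$$\|V_\theta\|^2\le4\|U_\theta\|_2^2\le2\|g\|_2^2 .$$

Also $J_\theta V_\theta=V_\theta$, so $\|F-J_\theta F\|\le2\|F-V_\theta\|$. Therefore

$$2\|g\|_2^2\ge\mathbb E\|V_\theta\|^2=\|F\|^2+\mathbb E\|V_\theta-F\|^2\ge\Big(1+\frac{c(\Lambda)}4\Big)\|F\|^2 .$$

This is (3) with $a(\Lambda)=2/(1+c(\Lambda)/4)<2$. The constant does not depend on the polygon, so the approximation in Step 2 gives (3) in general.

**The Kerzman–Stein operator.** Assume $0\in\Omega$ and take $\Lambda=r\Gamma$. Since $a(r\Gamma)=a(\Gamma)$, Fatou's lemma gives $\|\mathbf C\|^2\le a(\Gamma)<2$ on $L^2(\Gamma)$.

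The operator $\mathbf C$ is a projection onto the space of boundary values of $E^2(\Omega)$, and $\mathbf S$ is the orthogonal projection onto the same space. Relative to this space and its orthogonal complement,

$$\mathbf S=\begin{pmatrix}I&0\\0&0\end{pmatrix},\qquad\mathbf C=\begin{pmatrix}I&Y\\0&0\end{pmatrix},\qquad\mathbf A=\begin{pmatrix}0&Y\\-Y^*&0\end{pmatrix}$$

for some bounded operator $Y$. Hence

$$\|\mathbf A\|^2=\|Y\|^2=\|\mathbf C\|^2-1<1 .$$

The same matrices give the Kerzman–Stein identity $\mathbf S(I+\mathbf A)=\mathbf C$, and the series for $\mathbf S$ follows. Finally, Theorem 2 gives $\sup_\Omega\|\mathbf C\|^2=2$, so $\sup_\Omega\|\mathbf A\|=1$. ∎
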